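# THE ENDS OF THE RADIAL SPANNING TREE IN EVERY DIMENSION

Claude

*Autonomous unpublished manuscript*

We study the semi-infinite paths, or ends, of the radial spanning tree of a homogeneous Poisson point process of $\mathbb R^d$.

We first count them. In the plane, the number of ends crossing the circle of radius $r$ is almost surely equivalent to $2\sqrt{\pi r}/\sigma$, where $\sigma^2$ is the diffusion constant of the directed spanning forest. The corresponding number is of order $r\log r$ for $d=3$ and of order $r^{d-2}$ for $d\ge4$.

We then sort them by asymptotic direction. In the plane, no direction has three ends. For $d=3$, a fixed direction has a single end, but a dense set of directions have infinitely many. For $d\ge4$, every direction has a continuum of ends.

**1. Introduction.** The radial spanning tree (RST) links each point of a Poisson process to its nearest neighbor among the points closer to the origin. Baccelli and Bordenave [1] introduced it and, by the method of Howard and Newman [12], proved three facts in the plane: every end has an asymptotic direction, every direction is reached, and a dense set of directions are reached more than once. Garcia-Sanchez [11] recently extended these facts to all dimensions. They leave two questions open: how many ends share a direction, and how many cross a large sphere?

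Both have partial answers in the plane. Baccelli, Coupier and Tran [2] showed that a fixed direction almost surely has one end, and that the number $\chi_r$ of ends at radius $r$ has mean $o(r)$; see also [5]. The best bound so far, $\chi_r=o(r^{3/4+\varepsilon})$, is due to Coupier, Saha, Sarkar and Tran [8]. The absence of directions with three ends is conjectured in [6] and proved there for the hyperbolic RST; for exponential last passage percolation it goes back to [4]. For $d\ge3$ we know of no answer to either question, although the directed spanning forest is known to be connected exactly when $d\le3$ [10]. Simplified radial models have been related to the Brownian web in [7, 9].

In this paper we address both questions in every dimension. Several of our tools have precedents. The renewal events are a variant of those of [8], which were adapted to a single radial path in [11]. Lyapunov functions for the distance between two paths are customary for directed forests [10, 15]. The upper bound on $\chi_r$ follows the pairing argument of Bramson and Griffeath [3] for coalescing random walks.

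Section 2 states the results. Section 3 builds a Markov chain that describes up to three paths, and Section 4 derives estimates on one and two paths. Section 5 counts the ends and Section 6 sorts them by direction. Section 7 lists what remains open.

## 2. The radial spanning tree.

2.1. *Definition.* Let $d\ge2$ and let $N$ be a Poisson point process of intensity 1 on $\mathbb R^d$. We write $B(x,r)$ for the open ball, $B(r)=B(O,r)$, $S(r)=\partial B(r)$ and $\theta(x)=x/|x|$. The *ancestor* $\mathcal A(x)$ of $x\ne O$ is the point of $(N\cup\{O\})\cap B(|x|)$ nearest to $x$. The RST has the edges $(X,\mathcal A(X))$, $X\in N$. It is a.s. locally finite, since only finitely many $X\in N$ satisfy $|X-\mathcal A(X)|>|X|/2$. Replacing $B(|x|)$ by the half-space $\{y:y_1<x_1\}$ gives the directed spanning forest (DSF).

An *end* is a semi-infinite self-avoiding path $(X_n)$ from $O$. Let $\mathcal E(u)$ be the set of ends with $\theta(X_n)\to u$. Let $\chi_r$ be the number of vertices $X$ that lie on an end and satisfy $|\mathcal A(X)|<r\le|X|$. It is nondecreasing in $r$.

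2.2. *Notation.* The *path from* $x$ is $x,\mathcal A(x),\mathcal A^2(x),\dots$, where $x$ need not belong to $N$. Two paths *meet outside* $B(r)$ if they share a vertex of norm at least $r$. The *lens* of $x$ is $\bar B(x,|x-\mathcal A(x)|)\cap B(|x|)$; the points of $N$ in it determine $\mathcal A(x)$. Let $\mathcal F_s=\sigma(N\setminus B(s))$.

Constants $C_0$ (small) and $C_1$ (large) may change from line to line, and $\lesssim$ hides such a constant. Likewise $\ell_s$ is a power of $\log s$ whose exponent may change. Random variables have *light tails* if $\mathbb P(T>t)\le C_1\exp(-t^{C_0})$ uniformly. A quantity is *negligible* at scale $s$ if it is $O(s^{-A})$ for all $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Our counting variables have second moments polynomial in the scale, so such complements can be ignored in their expectations.

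We use Mecke's formula, and the fact that given the restriction of $N$ to a stopping set, $N$ is Poisson off that set [14].

2.3. *Summary of results.*

2.3.1. *Topology of the radial spanning tree.*

THEOREM 2.1.

(i) *If $d=2$, then a.s. $|\mathcal E(u)|\in\{1,2\}$ for every direction $u$.*

(ii) *If $d=3$, then for each fixed $u$, a.s. $|\mathcal E(u)|=1$. Moreover, a.s. the directions $u$ for which $\mathcal E(u)$ is infinite are dense.*

(iii) *If $d\ge4$, then a.s. $\mathcal E(u)$ has the cardinality of the continuum for every direction $u$.*

2.3.2. *Geometry of the radial spanning tree.* Let $\sigma^2>0$ be the asymptotic variance, per unit of progress, of a transverse coordinate of a DSF path (see Lemma 3.2). Put
$$\psi_2(r)=\sqrt r,\qquad \psi_3(r)=r\log r,\qquad \psi_d(r)=r^{d-2}\quad(d\ge4).$$

THEOREM 2.2. *If $d=2$, then a.s. and in $L^1$,*
$$\lim_{r\to\infty}\frac{\chi_r}{\sqrt r}=\frac{2\sqrt\pi}{\sigma}.$$
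*If $d\ge3$, then $C_0\psi_d(r)\le\mathbb E\chi_r\le C_1\psi_d(r)$ for large $r$, and a.s. $\chi_r$ obeys the same bounds for all large $r$.*

The intuition is that, in the time variable $1/r$, the directions of the paths resemble coalescing Brownian motions on the sphere of dimension $d-1$.

## 3. Local properties of the radial spanning tree.

3.1. *Heads.* For $0<s\le|x|$, the *head* $Y_s(x)$ at level $s$ is the first vertex $X$ of the path from $x$ such that $\bar B(X,|X|-s)\cap B(|X|)$ contains no point of $N$. This set misses $B(s)$, so the path up to its head is $\mathcal F_s$-measurable. Also $|Y_s(x)|\ge s$, and $Y_{s'}\circ Y_s=Y_{s'}$ for $s'\le s$.

Let $\Xi_s$ be the set of heads at level $s$ of infinitely many vertices. It is $\mathcal F_s$-measurable. By König's lemma it is the set of heads of the ends, so $\chi_s\le|\Xi_s|$.

Let $\ell$ be a large integer. We call $N$ *$\ell$-regular* on a ball $U$ if:

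- every ball of radius $\ell$ centered in $U$ meets $N$;
- $U$ contains no sequence of $n=\ell^{d+1}$ points of $N$ with decreasing norms, consecutive distances at most $2\ell$, and total decrease of norm at most $\ell$.

The mean number of such sequences is at most $|U|(C_1\ell^d)^{n-1}/(n-1)!$. So regularity fails with probability $\lesssim(1+|U|)e^{-\ell}$.

Suppose $N$ is $\ell$-regular. As long as a path stays at distance $2\ell$ from $U^c$, its edges have length at most $2\ell$, and a vertex $X$ and a later vertex $X'$ satisfy
$$|X-X'|\le4\ell^{d+1}(\ell+|X|-|X'|).\tag{1}$$
We call $N$ *regular at scale* $s$ if it is $\lceil(\log s)^2\rceil$-regular on $B(10s)$. This holds w.o.p. On this event all heads at a level $t\le9s$ have norm at most $t+\ell_s$, since a higher head would leave an empty ball next to $S(t)$.

REMARK. In [2, 8], $\chi_r$ counts the intersections of the edges of the ends with the circle. An edge with both endpoints outside $B(r)$ can enter $B(r)$ only if its lower endpoint has norm at most $r+\ell_r/r$, on the regularity event. So w.o.p. the two counts differ by at most $\ell_r$, and Theorem 2.2 covers both.

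3.2. *The underlying Markov chain.* Consider $k\le3$ paths. They are *coupled* if they are built on the same $N$. They are *independent* if each has its own copy of $N$, and $\mathcal F_s$ is then generated by all the copies.

Let $s$ be a positive multiple of 10. For $z\in S(s)$, the *gate* $\Gamma(z)$ is the event that $B(z,5)\cap B(s)$ contains exactly one point of $N$ and that this point lies in $B(z,1)$. A path is *ready* at level $s$ if its head $Y$ has $|Y|\le s+2$ and $N$ has no point in $(B(Y,3)\cap B(|Y|))\setminus B(s)$. Put $z=s\theta(Y)$. If the path is ready and $\Gamma(z)$ occurs, then $\mathcal A(Y)$ and $\mathcal A(z)$ both equal the gate point.

There is a *renewal* at level $s$, with *state* $\xi=(s,z_1,\dots,z_k)$, if all paths are ready, all the $\Gamma(z_j)$ occur and, in the coupled case, the $z_j$ are at mutual distances at least 10. There is a *merger* if two coupled paths have the same head. Level 0 always counts as a merger. Coupled paths with a renewal at level $s$ do not meet outside $B(s)$.

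A *step* from level $s$ leads to the highest multiple of 10, $s'\le s-10$, that carries a renewal or a merger. We stop at the first merger.

Let $\mathbb P_\xi$ be the law of the paths from $z_1,\dots,z_k$ given $\bigcap_j\Gamma(z_j)$. It has a bounded density with respect to $\mathbb P$, and with respect to the law attached to any subfamily of the $z_j$. Readiness at level $s$ and the gates of higher levels are $\mathcal F_s$-measurable. Hence, given $\mathcal F_s$ and a renewal with state $\xi$, the paths continue according to $\mathbb P_\xi$. The states thus form a Markov chain.

Put $\Delta=s-s'$. The *range* $T$ of a step is the maximum of $\Delta$ and of the distances from each starting point to the vertices of its path, up to the head at level $s'$. A step from $\xi$ inspects $N$ only in the balls $B(z_j,4T)$.

PROPOSITION 3.1. (i) *The range of a step from a state, or from deterministic points of a sphere $S(s)$, has light tails.*

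(ii) *The range of a step from $\mathcal F_s$-measurable heads at level $s$ is w.o.p. at most $\ell_s$.*

PROOF. Let $\ell$ be a large integer, $\rho=(C_1\log\ell)^{1/d}$, $q$ a large constant and $D=q+d+3$. Assume $50\ell^{q+1}\le s$. Let $\mathcal R$ be an event on which the starting points $x_j$ have norm at most $s+2\ell$ and $N$ is $\ell$-regular on each $B(x_j,\ell^D)$.

We make $\ell^q$ attempts, from multiples $s_0$ of 10 spaced $20\ell$ apart, the first just below $s$. Put $s_2=s_0-10\ell$ and $s_1=s_2+2$. An attempt succeeds if there is a renewal at $s_2$ or a merger at $s_0-20\ell$. This event belongs to $\mathcal F_{s_0-20\ell}$.

*Step I: low heads.* Let $Y_j$ be the heads at level $s_1$, and $F=\{|Y_j|\le s_1+2\rho\text{ for all }j\}$. On $\mathcal R\setminus F$, by (1), $B(s_0)$ contains an empty ball of radius $\rho$ within distance $C_1\ell^{d+2}$ of one of the heads at level $s_0$. Given $\mathcal F_{s_0}$, this has probability at most $1/2$, by the choice of $\rho$. So
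$$\mathbb P(F\mid\mathcal F_{s_0})\ge\tfrac12-\mathbb P(\mathcal R^c\mid\mathcal F_{s_0}).$$

*Step II: local modification.* Let $H$ be the union of $B(s_0)^c$, the lenses of the vertices preceding the $Y_j$, and the empty sets $\bar B(Y_j,|Y_j|-s_1)\cap B(|Y_j|)$. For independent paths there is one such set in each copy. It is a stopping set that misses $B(s_1)$, and the only points of $N$ in $H\cap B(s_0)$ are vertices of the paths. We condition on $N\cap H$ and work on $F$. If some $\mathcal A(Y_j)$ lies in $H$, it is a vertex of another path.

Suppose first that two coupled heads, say $Y_1$ and $Y_2$, are within distance $30\rho$. Require that $N\setminus H$ have a single point $W$ in $B(Y_1,100\rho)$, located in $B(s_1\theta(Y_1),1)\cap B(s_1)$. Each of $Y_1,Y_2$ then jumps, by at most $33\rho$, to $W$ or onto another path. This gives a merger at level $s_0-20\ell$.

Otherwise, require for each $j$ that $N\setminus H$ have exactly two points in $B(Y_j,10\rho)$, namely
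$$Y_j'\in B(s_1\theta(Y_j),1)\cap B(s_1),\qquad W_j\in B(s_2\theta(Y_j'),1)\cap B(s_2).$$
If some $\mathcal A(Y_j)$ lies in $H$, there is again a merger. If not, then $\mathcal A(Y_j)=Y_j'$ and $|Y_j-Y_j'|<|Y_j|-s_2$. So $Y_j'$ is the head at level $s_2$, it is ready, and $W_j$ is its gate point. This is a renewal.

In both cases the requirement has conditional probability at least $e^{-C_1\rho^d}=\ell^{-C_1}$.

*Step III: conclusion.* By Doob's inequality, all the $\mathbb P(\mathcal R^c\mid\mathcal F_{s_0})$ are at most $1/4$, except with probability $4\mathbb P(\mathcal R^c)$. For $q$ large, Steps I and II and (1) give
$$\mathbb P(T>\ell^D)\le5\mathbb P(\mathcal R^c)+e^{-\ell}.$$
In case (i), $\mathbb P(\mathcal R^c)\lesssim\ell^{dD}e^{-\ell}$; and if $50\ell^{q+1}>s$, then $T\le2s<\ell^D$ anyway. The bounded density transfers the estimate to $\mathbb P_\xi$. In case (ii), take for $\mathcal R$ regularity at scale $s$. □

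By a union bound, (ii) applies at once to any $\mathcal F_s$-measurable family of polynomially many $k$-tuples.

3.3. *Distribution of a step.* The *gap* $g$ of a state is the least distance between its points; a merger has gap 0. Primes refer to the next state. Let $t\le s/8$, with also $t\le g/8$ in the coupled case, and put $E=\{T<t\}$. On $E$ there is no merger, and with $\theta_j=\theta(z_j)$,
$$z_j'-z_j=V_j-(\Delta+O(T^2/s))\theta_j,\qquad V_j\perp\theta_j.\tag{2}$$

LEMMA 3.2. *Let $t$ be large enough.*

(i) *On $E$, the law of $(\Delta,V_1,\dots,V_k)$ is invariant under orthogonal maps of the spaces $\theta_j^\perp$, applied separately. Thus the $V_j\mathbb 1_E$ are centered and uncorrelated, with covariance $a$ times the projection on $\theta_j^\perp$. Both $a$ and $b:=\mathbb E[\Delta;E]$ lie in $[C_0,C_1]$.*

(ii) *For $k=2$, $a/b\to\sigma^2$ as $t\to\infty$, uniformly in the state.*

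(iii) *For a coupled pair with $g\le K$ and $s$ large, the step is a merger with $\Delta\le K+20$ with probability at least $p_K>0$.*

PROOF. (i) The event $E$, and the step on $E$, are determined by the configurations in the balls $B(z_j,4t)$. These configurations are independent and, up to rotation, identically distributed. The law of the $j$th one is invariant under the orthogonal maps fixing $z_j$, and applying such a map preserves $E$ and $\Delta$. This gives the symmetry.

The upper bounds follow from Proposition 3.1. For the lower bounds, take a unit vector $e_j\perp\theta_j$. Require that $B(z_j,20)\cap B(s)$ contain, besides the gate point, only a point within $1/10$ of $z_j-8.5\,\theta_j+e_j/2$ and a gate point for it at level $s-10$. This has probability at least $C_0$, and gives $\Delta=10$ and $|V_j|\ge1/4$.

(ii) As $s\to\infty$, the spheres near $z_j$ converge to hyperplanes. A step of bounded range is decided by finitely many comparisons, which are a.s. strict in the limit. Together with the uniform tails, this shows that $a$ and $b$ converge to their analogues for two independent DSF paths. The joint renewals of those paths cut each of them into i.i.d. pieces. Hence the limit of $a/b$ is the asymptotic variance per unit of progress.

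(iii) Take $K\ge10$ and require that the gate points be the only points of $N$ in $B(z_1,3K)\cap B(s)$. The higher one then has the lower one as its ancestor. At each level $s'\le s-10$, either the higher one is a head, and it is not ready, or the two heads coincide. The latter holds once $s'\le s-K-3$. □

Let $\mathcal Lf(g)=f''(g)+(d-2)f'(g)/g$ be the radial Laplacian of $\mathbb R^{d-1}$. A function given on $[10,\infty)$ is extended to $[0,10]$ by its value at 10.

LEMMA 3.3. *Let $k=2$, and suppose $|f^{(i)}(x)|\le Mx^{p-i}$ for $x\ge10$ and $i=1,2,3$. For $g$ large, with $a,b$ taken at $t=g/20$,*
$$\mathbb Ef(g')=f(g)+a\mathcal Lf(g)-\frac bs\,gf'(g)+O\Big(Mg^p\Big(\frac1{g^3}+\frac1{gs}\Big)\Big).\tag{3}$$
*Also $\mathbb E[\Delta|f(g')-f(g)|]\lesssim Mg^{p-1}$.*

PROOF. Put $w=z_1-z_2$. On $E$, (2) gives
$$w'-w=V_1-V_2-\Delta w/s+O(T^2/s).$$
Expand $f(|w|)$ to second order and use Lemma 3.2(i). Since $|\langle w/g,\theta_j\rangle|=g/(2s)$, the trace of the Hessian on $\theta_j^\perp$ is $\mathcal Lf(g)+O(Mg^p/s^2)$. The remaining terms have the stated size. Off $E$ we have $T\ge g/20$ and $|f(g')-f(g)|\lesssim MT^{|p|+1}$, so the contribution is $O(Mg^{p-3})$ by Proposition 3.1. The last bound follows from the same splitting. □

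## 4. The radial paths.

4.1. *Maximal deviation.* The next statement is a form of the deviation bounds of [1, 11], with the precision needed below.

PROPOSITION 4.1. (i) *Let $|x|\ge s\ge10$. The maximum of $\sqrt s\,|\theta(X)-\theta(x)|$, over the vertices $X\notin B(s)$ of the path from $x$, has light tails.*

(ii) *W.o.p. at scale $s$, on every path of the RST, the directions of the vertices outside $B(s)$ are within $\ell_s/\sqrt s$ of each other.*

PROOF. (i) Use the chain with $k=1$, and set $\theta'=\theta$ for a step to level 0. During a step from level $t$, directions move by $O(T/t)$. By symmetry, $\mathbb E\theta'=(1-O(t^{-2}))\theta$.

Each level carries at most one step. So the centered increments, indexed by decreasing $t$, are martingale differences with $L^p$ norms at most $p^{C_1}/t$, for $p\ge2$. Since $\sum_{t\ge s}t^{-2}\lesssim1/s$, the Burkholder and Minkowski inequalities bound the $L^p$ norm of the maximal sum by $p^{C_1}/\sqrt s$. The drift, the first step, and the deviations within steps obey the same bound. These moment bounds give light tails.

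(ii) For each $j\ge0$, apply (i) and Mecke's formula to the points of $N$ in $B(2^{j+2}s)$, with $2^js$ in place of $s$. By regularity, a path has a vertex in each dyadic annulus that it crosses. Sum the bounds over $j$. □

It follows that every end has a direction. By compactness, every direction has an end, as in [12]. Moreover, w.o.p. the ends in $\mathcal E(u)$ stay within angle $\ell_s/\sqrt s$ of $u$ outside $B(s)$, for all $u$.

4.2. *Coalescence of two paths.* In this subsection we start a coupled pair from a state of level $s$ and gap $g$. Define
$$h(L)=1\quad(d=2),\qquad h(L)=1/\log L\quad(d=3),\qquad h(L)=L^{3-d}\quad(d\ge4).$$

LEMMA 4.2. *Suppose $L\ge C_1$, $g\le L$ and $s\ge C_1L^2\log(2/h(L))$. If the merger occurs at level $s-\zeta$, then $\mathbb Ee^{-\zeta/L^2}\ge C_0h(L)$.*

PROOF. Let $\Psi$ be the radial fundamental solution of $\lambda^2$ minus the Laplacian in $\mathbb R^{d-1}$. It is positive and strictly decreasing, and $\mathcal L\Psi=\lambda^2\Psi$. With constants depending on $\lambda$, we have $x^i|\Psi^{(i)}(x)|\lesssim x^{3-d}$ for $1\le i\le3$, $x^{3-d}\lesssim\Psi(x)$ on $(0,2]$, and $\Psi(10/L)\lesssim1/h(L)$. Put $q=5/2-d$ and
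$$f(g)=\Psi(g/L)-L^{d-3}g^q/q,\qquad\text{so that}\qquad\mathcal Lf=\lambda^2L^{-2}\Psi(g/L)+\tfrac12(g/L)^{3-d}g^{-5/2}.$$

Consider a state of level at least $s/2$ with $K\le g\le2L$, and apply (3) with $p=3-d$. The last two terms of (3) are $O((g/L)^{3-d}(g^{-3}+1/s))$. They are absorbed by $a\mathcal Lf$ when $K$ and $s/L^2$ are large in terms of $\lambda$. So
$$\mathbb Ef(g')\ge f(g)+\tfrac a2\lambda^2L^{-2}\Psi(g/L),\qquad\mathbb E[\Delta|f(g')|]\le C_1\Psi(g/L),$$
where this $C_1$ does not depend on $\lambda$.

Fix $\lambda$ large. Then $e^{-(s-s_n)/L^2}f(g_n)$ is a submartingale until the gap leaves $(K,2L]$ or the level falls below $s/2$. It starts above $\Psi(1)-o(1)$ as $L\to\infty$. It is at most $\Psi(2)+o(1)$ if the gap exceeds $2L$. It is as small as we wish if the level is below $s/2$, since $f\lesssim1/h(L)$.

The same bound on $f$ now shows that the discounted probability of reaching a gap at most $K$ above level $s/2$ is at least $C_0h(L)$. Conclude with Lemma 3.2(iii). □

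LEMMA 4.3. *Let $s$ be large.*

(i) *If $d=2$ and $g\le s^{1/5}$, the merger occurs at a level at least $s-s^{3/4}$ with probability $1-O(s^{-1/15})$.*

(ii) *If $d=3$, $g\le s^{0.55}$ and $r=\exp((\log s)^{1/10})$, the paths meet outside $B(r/2)$ with probability $1-O((\log s)^{-1/3})$.*

(iii) *Let $d=3$, $0<\eta\le1/100$ and $s^{1/2-\eta}/2\le g\le s^{1/2+\eta}$. The probability that some step ends above level $s^{1-\eta}$ with a gap at most $s^{1/3}$ is at most $24\eta+o(1)$.*

PROOF. (i) Let $U=A+\sqrt g$, with $U=0$ after the merger. Stop at the merger, at a gap above $s^{1/3}$, or at a level below $s-s^{3/4}$. For gaps above a large $K$, (3) gives a drift at most $-C_0g^{-3/2}$. For gaps at most $K$, Lemma 3.2(iii) gives a drift at most $-1$, if $A$ is large.

So the drift is at most $-C_0s^{-1/2}$ throughout, and $U_0\lesssim s^{1/10}$. The gap exceeds $s^{1/3}$ with probability $O(s^{-1/15})$. The mean number of steps, and hence the mean descent, is $O(s^{3/5})$. Markov's inequality concludes.

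(ii) Let $f(g)=A+\log g-g^{-1/2}$. At level $t$ put $U=f(g)(\log t)^{-3/2}$, with $U=0$ after the merger. Suppose $t\ge r$ and $K\le g\le t^{0.6}$. As $\mathcal Lf=-g^{-5/2}/4$, (3) gives $\mathbb Ef(g')\le f(g)-0.98\,\mathbb E\Delta/t$ for $K$ large. The change of the factor $(\log t)^{-3/2}$ adds, in the same units, at most
$$\Big(\frac32+o(1)\Big)\frac{\mathbb E[\Delta f(g')]}{t\log t}\le(0.9+o(1))\frac{\mathbb E\Delta}t.$$
So $U$ has negative drift. By Lemma 3.2(iii), it also does for $g\le K$, if $A$ is large.

Hence a renewal below level $r$ is reached, with all earlier gaps at most $t^{0.6}$, with probability $\lesssim(\log s)^{-1/2}(\log r)^{3/2}$. By Propositions 4.1 and 3.1, a larger gap, or a step from above $r$ to below $r/2$, has negligible probability at scale $r$.

(iii) Stop at the first gap at most $s^{1/3}$ or the first level below $s^{1-\eta}$. By (3), $\log(g\vee10)$ has drift at least $-b/t-O(1/s+s^{-1/3}/t)$ at level $t$. There are at most $s$ steps, and $\sum\Delta/t\le\eta\log s+1$. So the mean of the final value is at least $(1/2-2\eta)\log s-O(1)$.

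By Proposition 4.1, the final gap is w.o.p. at most $s^{1/2+2\eta}$. If $P$ is the probability in question, this gives $P/6\le4\eta+o(1)$. □

4.3. *Spreading of two paths.*

LEMMA 4.4. *Let $0<\gamma<(d-1)/2$, $\varepsilon>0$ and $r^\varepsilon\le L\le\sqrt r$. Start two paths from a state, or from deterministic points, at a level at least $3r$. Let $G$ be the event that their heads at level $r$ are within distance $L$. In the coupled case, include in $G$ that all steps ending above level $r$ have gaps above $r^\varepsilon$. Then $\mathbb P(G)\lesssim(L^2/r)^\gamma$.*

PROOF. By Proposition 3.1, we may start from a renewal at a level in $[2r,3r]$, and assume that all ranges are below $t=r^{\varepsilon/10}$. In the coupled case we stop at a gap below $r^\varepsilon$. At level $s$ put
$$\tau=s-r+L^2,\qquad\kappa=\frac1{4(\beta+1)\sigma^2},\qquad U=\tau^{\beta-\gamma}(\tau+\kappa g^2)^{-\beta}.$$
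As a function of $\tau$ and $w=z_1-z_2$, $U$ satisfies $|\partial_\tau^j\nabla^iU|\lesssim U\tau^{-j}(\tau+g^2)^{-i/2}$. The expansion of Lemma 3.3 therefore gives the drift
$$a\mathcal LU-b\,\partial_\tau U+O\big(U(r^{-1}+\tau^{-3/2})\big).$$
With $y=\kappa g^2/(\tau+\kappa g^2)\in[0,1]$, Lemma 3.2(ii) yields
$$a\mathcal LU-b\,\partial_\tau U=\frac{bU}\tau\Big(\gamma-\beta y^2-\frac{(1-y)\beta(d-1)}{2(\beta+1)}+o(1)\Big).$$
For a large fixed $\beta$, this is negative for all $y$. The factors $1+O(r^{-1}+\tau^{-3/2})$ have a bounded product over the levels.

Hence $\mathbb EU\lesssim r^{-\gamma}$ at the first renewal below level $r+t$. On $G$, by (1), the gap there is w.o.p. at most $2L$, so that $U\ge C_0L^{-2\gamma}$. □

## 5. The number of ends.

5.1. *Upper bound.* Let $\Xi$ be an $\mathcal F_R$-measurable set of heads at level $R$. Put $n(s)=\mathbb E|Y_s(\Xi)|$, which is nondecreasing in $s\le R$.

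LEMMA 5.1. *Suppose $L\ge\ell_s$ and $s\ge C_1L^2\log(2/h(L))$. Fix a grid of cubes of diameter $L/2$, and suppose that $Y_s(\Xi)$ meets on average at most $\mu$ cubes, where $\mu\ge1$. If $n(s)\ge2\mu$, there is $t\in[L^2,C_1L^2\log(2/h(L))]$ such that*
$$n(s-t)\le\exp(-C_0\,t\,h(L)/L^2)\,n(s).$$

PROOF. Pair up the heads within each cube. This gives on average at least $n(s)/4$ disjoint pairs, and each pair that merges lowers the number of heads by one. Apply Proposition 3.1(ii) and Lemma 4.2 to each pair. Setting $n=0$ at nonpositive levels, we get
$$\int_0^\infty e^{-x}\big(n(s)-n(s-xL^2)\big)\,dx\ge C_0h(L)n(s).$$
The range $x>x_0=C_1\log(2/h(L))$ contributes at most half of the right side. Since $\int_0^\infty e^{-x}(x\vee1)\,dx<2$, some $x\in[1,x_0]$ satisfies $n(s)-n(s-xL^2)\ge C_0xh(L)n(s)$. □

PROPOSITION 5.2. *Let $\Xi$ be the set of all heads at level $R$, and let $\ell_R\le t\le R/2$. Then $n(R-t)\lesssim(R/L)^{d-1}$, where $L^2/h(L)=t$. In particular,*
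$$n(R-t)\lesssim R^{d-1}t^{-1/3},\qquad\mathbb E\chi_r\le\mathbb E|\Xi_r|\lesssim\psi_d(r).$$

PROOF. At all levels in $[R/2,R]$ we may take $\mu=\mu(L)=C_1(R/L)^{d-1}$. Let $L_j=2^jL_0$, where $L_0$ is a large power of $\log R$. As $n(R)\le R^d$, repeated use of Lemma 5.1 brings $n$ below $2\mu(L_0)$ within a descent $\ell_R$. It then brings $n$ from $2\mu(L_{j-1})$ to $2\mu(L_j)$ within a descent $C_1L_j^2/h(L_j)$. These descents grow geometrically, and we stop just before their sum exceeds $t$. For the last bound take $R=2r$ and $t=r$. □

5.2. *Lower bound for $d\ge3$.*

PROPOSITION 5.3. *If $d\ge3$, then $\mathbb E\chi_r\ge C_0\psi_d(r)$ for large $r$.*

PROOF. Let $x_1,x_2$ be independent and uniform on $S(R)$. Let $P_R$ be the probability that their coupled paths meet outside $B(r)$. With probability tending to 1 as $R\to\infty$, every path from $S(R)$ uses one of the vertices counted by $\chi_r$. The Cauchy–Schwarz and Jensen inequalities then give
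$$\liminf_{R\to\infty}P_R\ge\mathbb E(1/\chi_r)\ge1/\mathbb E\chi_r.$$

To bound $P_R$, build the paths on independent copies $N_1,N_2$. Let $\Lambda_j$ be the union of the lenses of the vertices of path $j$ outside $B(r)$. The process equal to $N_1$ on $\Lambda_1$ and to $N_2$ elsewhere is Poisson. If $\Lambda_1\cap\Lambda_2=\varnothing$, it produces the same two paths outside $B(r)$, and they do not meet there. So $P_R\le\mathbb P(\Lambda_1\cap\Lambda_2\ne\varnothing)$.

Denote the successive levels, gaps and ranges of the independent pair by $s_n,g_n,T_n$. The lenses of step $n$ lie in $B(s_n)$ and within $4T_n$ of its starting points. They avoid $B(s_{n+1})$, except the last one of each path, which lies within distance 5 of the next starting point. An overlap therefore forces $g_n\le8T_n$ for some $n$ with $s_n\ge r$.

Rotating $(N_1,x_1)$ and $(N_2,x_2)$ separately shows that, given all levels and ranges, the two directions at each step are independent and uniform. Hence
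$$P_R\lesssim\sum_{t\ge r}t^{1-d}\lesssim r^{2-d},$$
which settles the case $d\ge4$.

For $d=3$, consider the steps from levels in $[s,2s)$. W.o.p., $g_n\le8T_n$ implies $g_n\le s^{1/3}$. Let $f(g)=\Phi(g/\sqrt s)$, where $\Phi$ is smooth and decreasing, equal to $\log(1/x)$ for $x\le1/2$ and to $x^{-4}$ for $x\ge2$. Apply (3) with $p=0$ if $g\le\sqrt s$, and with $p=-4$ otherwise. For $g\ge s^{1/3}$ this gives
$$\mathbb Ef(g')\le(1+C_1/s)f(g).$$
At the first renewal in the block, uniformity gives $\mathbb Ef(g)\lesssim1/s$. There are at most $s$ steps in the block, and $f(s^{1/3})=\frac16\log s$. So a gap at most $s^{1/3}$ occurs with probability $\lesssim1/(s\log s)$. Summing over $s=2^jr$ gives $\limsup_R P_R\lesssim1/(r\log r)$. □

5.3. *The constant in the plane.* Let $d=2$. On $\{T<t\}$, the angular increments $\alpha_j$ of a step are odd functions of the $V_j$ given $\Delta$. By Lemma 3.2 they are centered and uncorrelated, with second moment $(a+O(1/s))/s^2$.

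LEMMA 5.4. *Consider a coupled state of level in $[r^{1.04},r^{1.06}]$ whose two points make an angle $\varphi\le r^{-0.51}$. Uniformly in such states, the probability that the paths do not meet outside $B(r)$ is*
$$(1+o(1))\frac{\varphi\sqrt r}{\sigma\sqrt\pi}+O(r^{-1/20}).$$

PROOF. Put $\varphi_*=r^{-9/10}$ and $t=r^{1/100}$. Stop when the angle is at most $\varphi_*$ or the level is at most $r$. W.o.p. all ranges are below $t$ and the angle stays below 1, and we discard the complement. Let $P_*$ be the probability of stopping with an angle above $\varphi_*$.

For $\varsigma>0$ and $\kappa\in\{1/10,9/10\}$, put
$$r_0=r-r^\kappa,\qquad\tau=\frac1{r_0}-\frac1s,\qquad v=\operatorname{erf}\Big(\frac\varphi{2\varsigma\sqrt\tau}\Big).$$
Then $\partial_\tau v=\varsigma^2\partial_\varphi^2v\le0$ and $|\partial_\tau^j\partial_\varphi^iv|\lesssim\tau^{-j-i/2}$. Since $\tau s^2\ge s-r_0$, Taylor's formula gives the drift
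$$s^{-2}(a-\varsigma^2b)\,\partial_\varphi^2v+O\big((s-r_0)^{-3/2}\big).$$
The errors add up to $O(r^{-1/20})$. The initial value is $v_0=(1+o(1))\varphi\sqrt r/(\varsigma\sqrt\pi)$.

Take $\varsigma<\sigma$ and $\kappa=1/10$. The main term of the drift is nonpositive. On the event defining $P_*$, the final value of $v$ is 1 up to a negligible error. So $P_*\le v_0+O(r^{-1/20})$.

Take $\varsigma>\sigma$ and $\kappa=9/10$. The main term is nonnegative, and $v\lesssim r^{-0.35}$ whenever the angle is at most $\varphi_*$. So $P_*\ge v_0-O(r^{-1/20})$.

On the event defining $P_*$, the paths do not meet outside $B(r)$. This gives the lower bound on letting $\varsigma\downarrow\sigma$. Otherwise, by Lemma 4.3(i), they meet outside $B(r-2r^{3/4})$, except with probability $O(r^{-1/15})$. Running the same argument with $r+4r^{3/4}$ in place of $r$, and letting $\varsigma\uparrow\sigma$, gives the upper bound. □

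PROPOSITION 5.5. *If $d=2$, then $\mathbb E\chi_r\sim2\sqrt{\pi r}/\sigma$.*

PROOF. Let $R=r^{1.05}$. Meeting outside $B(r)$ is an equivalence relation on $\Xi_R$ with $\chi_r$ classes. Order $\Xi_R$ cyclically by direction. The angles between neighbors add up to $2\pi$. W.o.p. each is at most $\ell_R/\sqrt R$, because every direction has an end. The first step of a neighboring pair is w.o.p. a merger or changes its angle by at most $\ell_R/R$.

Now $\chi_r$ is at most 1 plus the number of inequivalent neighbors. Lemma 5.4 and Proposition 5.2 give
$$\mathbb E\chi_r\le(1+o(1))\frac{2\pi\sqrt r}{\sigma\sqrt\pi}+O(\sqrt R\,r^{-1/20}),$$
and the last term is $o(\sqrt r)$.

For the lower bound, select an $\mathcal F_R$-measurable subfamily whose consecutive angles lie in $[r^{-0.52},4r^{-0.52}]$, and an end through each selected head. W.o.p. the directions of these ends are distinct and in the same cyclic order as the heads.

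Edges of the planar RST do not cross [2, Appendix]. If two selected ends are equivalent, their parts beyond the last common vertex form a curve that separates the plane. The selected ends with directions in one of the two arcs between theirs must meet this curve to reach $O$. They do so at a vertex, so they belong to the same class.

Hence the classes are cyclic intervals, and $\chi_r$ is at least the number of inequivalent neighbors in the subfamily. Lemma 5.4 gives the matching bound, with an error $O(r^{0.52-0.05})$. □

5.4. *Concentration.*

LEMMA 5.6. *Let $\delta=1/(400d)$. W.o.p. every cap of angular radius $r^{-1/2+\delta}$ contains the directions of at most $r^{(d-1)/2-\delta}$ points of $\Xi_r$. Moreover,*
$$\operatorname{Var}\chi_r\lesssim r^{(d-1)/2-\delta}\,\mathbb E\chi_r.$$

PROOF. Let $t=r^{1/100}$. Mark $Y\in N$ if it is the head at level $r$ of a vertex $X\notin B(r+t)$ such that the lenses from $X$ to $Y$ lie in $B(Y,t^2)$. Marking depends only on $N\cap B(Y,t^2)$. By (1), w.o.p. all points of $\Xi_r$ are marked.

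By Proposition 5.2 and isotropy, a cap of twice the stated radius has on average $\lesssim r^{(d-1)(1/2+\delta)}t^{-1/3}$ marked points. Cut it into cells of angular diameter about $t^2/r$. W.o.p. each cell has at most $t^{2d+1}$ marked points. The cells split into boundedly many classes, within which the counts are independent. By Hoeffding's inequality, the total exceeds its mean by at most $r^{(d-1)(1/2+\delta)/2}t^{2d+2}$ w.o.p. Both terms are $o(r^{(d-1)/2-\delta})$. A union bound over a net of caps proves the first assertion.

Let $\omega=r^{-1/2+\delta}$. Let $\tilde\chi_r$ count those $X$ counted by $\chi_r$ that have infinitely many descendants joined to $X$ through lenses, including that of $X$, contained in the cone of directions within $\omega$ of $\theta(X)$. By Proposition 4.1 and regularity, $\tilde\chi_r=\chi_r$ w.o.p.

Split $\tilde\chi_r=\sum Z_i$ according to cells of directions of diameter about $\omega/2$. Each $Z_i$ is independent of all but boundedly many others, so $\operatorname{Var}\tilde\chi_r\lesssim\sum\mathbb EZ_i^2$. The first assertion bounds every $Z_i$ by $r^{(d-1)/2-\delta}$ w.o.p. □

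5.5. *Proof of Theorem 2.2.* The statements on the mean are Propositions 5.2, 5.3 and 5.5. They give $\mathbb E\chi_r\ge C_0r^{(d-1)/2}$ in all dimensions, so $\operatorname{Var}(\chi_r/\mathbb E\chi_r)\lesssim r^{-\delta}$. Thus $\chi_r/\mathbb E\chi_r\to1$ in $L^2$, and a.s. along each sequence $r=(1+\varepsilon)^n$. The monotonicity of $\chi_r$ completes the proof. □

## 6. The ends with a given direction.

6.1. *The plane: proof of Theorem 2.1*(i). We already know that $\mathcal E(u)\ne\varnothing$. Let $\eta=1/100$ and let $\varepsilon>0$ be small.

*Step I: three paths.* Take three $\mathcal F_s$-measurable heads at level $s$ in an arc of directions of length $s^{-1/2+\varepsilon}$. We claim that, up to an error of negligible mean, the conditional probability that they have three distinct heads at level $r=s^{1-\eta}$ is $\lesssim s^{-\eta+2\varepsilon}$.

By Proposition 3.1 we may start from a renewal. Order the three paths by angle, and let $\varphi_1,\varphi_2$ be the two consecutive angles. Stop when one of them is at most $r^{-9/10}$ or the level is below $2r$. As in Lemma 5.4, we may assume that the ranges are below $r^{1/100}$ and the angles stay below 1. At level $s_n$, the product $\varphi_1\varphi_2$ becomes
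$$(\varphi_1+\alpha_2-\alpha_1)(\varphi_2+\alpha_3-\alpha_2),$$
so its drift is $-\mathbb E\alpha_2^2\le-C_0/s_n^2$. Hence $\mathbb E\sum\Delta_n/s_n^2\lesssim s^{-1+2\varepsilon}$.

Reaching level $2r$ requires this sum to exceed $C_0/r$, which has probability $\lesssim s^{-\eta+2\varepsilon}$. If instead we stop at a small angle, Lemma 4.3(i) makes that pair merge above level $r$, except with probability $O(r^{-1/15})$. This proves the claim.

*Step II: counting triples.* Put $R_i=R^{(1-\eta)^i}$. Fix $I$ with $(1-\eta)^I\le\delta/2$, and then $\varepsilon<\delta/(4I)$. By Proposition 4.1, a triple in an arc of length $R^{-1/2+\varepsilon}$ at level $R$ satisfies w.o.p. the hypothesis of Step I at each level $R_i$. So it has distinct heads at level $R_I$ with probability $\lesssim R^{-1+\delta/2+2\varepsilon I}$.

Consider the triples of $\Xi_R$ that lie in such an arc and contain two cyclic neighbors. By Proposition 5.2 and Lemma 5.6, their mean number is $\lesssim R^{1/2}R^{1/2-\delta}$. So the probability that one of them has distinct heads at level $R_I$ is $\lesssim R^{-\delta/2+2\varepsilon I}$, which tends to 0.

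Suppose that three ends share a direction. For large $R$, their heads at level $R$ lie in such an arc, and their heads at level $R_I$ are distinct. The map $Y_{R_I}$ then takes at least three values on the points of $\Xi_R$ in the arc. Two neighbors have different values and another point has a third value, which gives a triple as above. Hence this event has probability 0. □

6.2. *Dimension three: a fixed direction.* Fix $u$, and write $\lambda=\log R$. Let $\Xi$ consist of the points of $\Xi_R$ with directions within $\ell_R/\sqrt R$ of $u$. W.o.p. it contains the heads of all ends in $\mathcal E(u)$. By isotropy and Proposition 5.2, $\mathbb E|\Xi|\le\lambda^{C_1}$.

Let $\sqrt R/2\le s\le R/\ell_R^2$. By Propositions 3.1(ii) and 4.1(i), on average at most one point of $Y_s(\Xi)$ has a direction farther than $3\lambda^{1/20}/\sqrt s$ from $u$. So Lemma 5.1 applies with
$$L^2=s\lambda^{-1/20},\qquad\mu=C_1\lambda^{3/20},\qquad h(L)\ge C_0/\lambda.$$
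As long as $n(s)\ge2\mu$, each use of the lemma lowers $\log n$ by at least $C_0\lambda^{-19/20}t/s$. Over the whole range of levels, the ratios $t/s$ would add up to at least $C_0\lambda$. The total decrease $C_0\lambda^{1/20}$ would exceed $\log\mathbb E|\Xi|$. Hence $n(s_0)\lesssim\lambda^{3/20}$ for $s_0=\sqrt R/2$.

W.o.p. the points of $Y_{s_0}(\Xi)$ are within distance $\ell_R\sqrt{s_0}$ of each other. Pair one of them with each of the others and apply Lemma 4.3(ii). With probability $1-O(\lambda^{3/20-1/3})$, all their paths meet outside a ball whose radius tends to infinity with $R$. Two distinct ends have a last common vertex, so a.s. $|\mathcal E(u)|=1$. □

6.3. *Dimension three: exceptional directions.* For $m\ge2$ put $\eta_m=1/(100m^2)$. Fix a large $R$, an integer $m_0$ chosen below, and a finite $R^{-1/2}$-dense set of directions. To each $u$ in this set attach points $x_1(u),\dots,x_{m_0}(u)$ of $S(R)$ within distance $\sqrt R$ of $Ru$, at mutual distances at least $R^{1/2-\eta_{m_0}}$.

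Call $u$ *$(m,s)$-good* if the heads at level $s$ of $x_1(u),\dots,x_m(u)$ are at mutual distances at least $s^{1/2-\eta_m}$. This property is inherited by smaller $m$.

*Step I: one change of scale.* Write $\eta=\eta_m$ and $s'=s^{1-\eta}$. Let $\mathcal D$ be an $\mathcal F_s$-measurable set of $(m,s)$-good directions. We claim that there is $r_m$ such that, for $r_m\le s\le R$, the following holds with probability at least $1-1/s$: if $\mathcal D$ is $s^{-1/2+\eta/4}$-dense, then its $(m,s')$-good elements are $(s')^{-1/2+\eta/4}$-dense.

Take a cap of radius $\frac14(s')^{-1/2+\eta/4}$. It contains at least $C_0(s')^{\eta/4}$ disjoint subcaps of radius $\omega=(s')^{-1/2+\eta/8}$. Choose $u_i\in\mathcal D$ within $\omega/2$ of the center of the $i$th subcap.

Let $A_i$ be the event that $u_i$ is $(m,s')$-good and that the lenses of its $m$ paths, from the heads at level $s$ to those at level $s'$, lie in the cone over that subcap. Given $\mathcal F_s$, these events are independent.

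The cone condition holds w.o.p. by Proposition 4.1. For each pair among the $m$ paths, use Proposition 3.1(ii), then Lemma 4.3(iii), then Lemma 4.4 with $r=s'$, $L=(s')^{1/2-\eta}$ and $\varepsilon=1/3$. The pair ends too close with conditional probability at most $24\eta+o(1)$, up to an error of negligible mean. So w.o.p. $\mathbb P(A_i\mid\mathcal F_s)\ge1/2$ for all $i$, and w.o.p. some $A_i$ occurs. A union bound over a net of caps proves the claim.

*Step II: iteration.* Take the $r_m$ increasing, with $r_m^{\eta_m}\ge2$, and large enough for the initial points to exist. Let $m(s)=\max\{m:r_m\le s\}$ and $m_0=m(R)$. Fix $n\ge2$, and apply Step I along the levels
$$s_0=R,\qquad s_{i+1}=s_i^{1-\eta_{m(s_i)}},$$
until the level falls below $r_n$. With probability at least $1-2/r_n$, we obtain an $r_n^{-1/8}$-dense set of directions $u$ with the following property: for every $n\le m\le m(R)$, the points $x_1(u),\dots,x_m(u)$ have distinct heads at level $r_m$.

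With at least the same probability, this occurs for infinitely many integers $R$. Choose such directions $u_R$ near a given direction. By local finiteness, there is a subsequence along which $u_R\to u$ and, for each $j$, the path from $x_j(u_R)$ converges to an end. These ends lie in $\mathcal E(u)$ by Proposition 4.1.

They are distinct. Indeed, two paths that share a vertex of large enough norm have the same head at level $r_m$, because only finitely many vertices satisfy $|X-\mathcal A(X)|>|X|/2$. Letting $n\to\infty$ completes the proof of Theorem 2.1(ii). □

6.4. *Higher dimensions: proof of Theorem 2.1*(iii). We now reveal $N$ from the origin outward. Let $\mathcal G_s=\sigma(N\cap B(s))$. We use the Clark–Ocone formula of Last and Penrose [13]: for a bounded functional $F$,
$$\mathbb E[F\mid\mathcal G_s]=\mathbb EF+\int_{B(s)}H(y)\,(N(dy)-dy),\qquad H(y)=\mathbb E[F(N\cup\{y\})-F(N)\mid\mathcal G_{|y|}],\tag{4}$$
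where $H$ is predictable for the time $|y|$.

Number the vertices $X_0,X_1,\dots$ by increasing norm. Let $e_r(x)$ be the first vertex in $B(r)$ of the path from $x$. For powers of two $r\le s\le R/8$, define
$$M_s^{r,j}(u)=\mathbb P(e_r(Ru)=X_j\mid\mathcal G_s)$$
for every $u$, by integrating over $N\setminus B(s)$. We show that, with probability $1-O(1/r_0)$ uniformly in $R$,
$$M_s^{r,j}(u)\le C_1r^{-1/20}\qquad\text{for all }u,\ j\text{ and }r_0\le r\le s\le R/8.\tag{5}$$

*Step I: one direction.* For $s\le|y|\le2s$ put $p(y)=\mathbb P(|Y_{|y|}(Ru)-y|\le\ell_s)$. Since $(d-1)/2>5/4$, Lemma 4.4 shows that two independent heads at level $|y|$ are within distance $2\ell_s$ with probability $\lesssim s^{-5/4}$. Therefore
$$\sup p\lesssim s^{-1/2},\qquad\int_{s\le|y|\le2s}p(y)^2\,dy\lesssim\ell_s\,s^{-1/4}\lesssim s^{-1/5}.$$

Let $\varepsilon_t$ be the conditional probability, given $\mathcal G_t$, that $N$ is not regular at scale $s$. By Doob's inequality, w.o.p. $\sup_t\varepsilon_t\le s^{-d}$.

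Take $F=\mathbb 1\{e_r(Ru)=X_j\}$. Adding a point $y$ with $s\le|y|\le2s$ changes $F$ only if $y$ lies in the lens of a vertex of the path. That vertex has norm above $|y|$ and does not precede the head at level $|y|$. If $N$ is regular, (1) then puts the head within $\ell_s$ of $y$. The head is independent of $\mathcal G_{|y|}$, so
$$|H(y)|\le p(y)+\varepsilon_{|y|}.$$

Replace $H$ by 0 where $\varepsilon_{|y|}>s^{-d}$. On the annulus we then have $|H|\le v$ and $\int H^2\le v^2$, with $v=C_1s^{-1/10}$. Let $J$ be the stochastic integral over the annulus. The exponential supermartingale and the inequality $e^x-1-x\le x^2$ for $|x|\le1$ give $\mathbb Ee^{\pm J/v}\le e$. By (4), w.o.p.
$$|M_{2s}^{r,j}(u)-M_s^{r,j}(u)|\le s^{-1/20}.\tag{6}$$
A union bound covers all $r\le s$, all $j\le s^{d+1}$ (which w.o.p. includes every vertex of $B(r)$), and all $u$ in a net of mesh $(2s)^{-3d-2}$.

Similarly, $e_r(Ru)$ is within $\ell_r$ of the head at level $r$ when $N$ is regular. So w.o.p. $M_r^{r,j}(u)\lesssim r^{-1/2}$ for all $u$ and $j$.

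*Step II: all directions.* Let $|u-u'|\le s^{-3d-2}$. Apply to $N\setminus B(s)$ the rotation in the plane of $u,u'$ that takes $u$ to $u'$. This preserves the conditional law given $\mathcal G_s$, and carries the path from $Ru$, up to its head at level $s$, to the path from $Ru'$.

The two paths then enter $B(s)$ at the same vertex, unless one of two things happens. Either the head lies outside $B(2s)$, which has negligible conditional probability. Or $B(2s)$ contains three distinct vertices $X,Y,Y'$ with
$$\big||X-Y|-|X-Y'|\big|\le4s^{-3d-1}.$$
The latter event does not depend on $u,u'$, and has probability $O(s^{-2})$ by Mecke's formula. By Markov's inequality, except with probability $O(1/s)$,
$$|M_s^{r,j}(u)-M_s^{r,j}(u')|\lesssim1/s\qquad\text{for all such }u,u'\text{ and all }r,j.$$
This extends (6) to all $u$, up to a constant factor. Summing over the dyadic scales proves (5).

*Step III: a measure without atoms.* Take $s=R/8$, and let $\mu_{R,u}$ be the conditional law of $e_s(Ru)$ given $\mathcal G_s$. Restrict it to the vertices of norm at least $s/2$ with directions within $s^{-1/3}$ of $u$. By Proposition 4.1(i) and the bound on $\varepsilon_s$, w.o.p. this restriction has mass at least $1/2$ for every $u$.

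With probability $1-O(1/r_0)$, this property and (5) hold for infinitely many $R$. On that event, fix any $u$. View $\mu_{R,u}$ as a measure on the compact space of finite or semi-infinite self-avoiding paths from $O$, and take a weak limit along those $R$.

The limit has mass at least $1/2$, and it is carried by $\mathcal E(u)$ by Proposition 4.1(ii). By (5), the open set of paths that leave $B(r)$ from a given vertex has mass at most $C_1r^{-1/20}$, for every dyadic $r\ge r_0$. So the limit has no atom. The compact set $\mathcal E(u)$ therefore has the cardinality of the continuum. Letting $r_0\to\infty$ concludes the proof. □

## 7. Open problems.

For $d\ge3$ we have found the order of $\chi_r$, but we have not shown that $\chi_r/\psi_d(r)$ converges. By Lemma 5.6 and monotonicity, this is a question about the mean only.

In dimension three we do not know whether some direction has uncountably many ends, nor the Hausdorff dimension of the set of directions with several ends.
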